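# The Lee-Huang-Yang formula and order by disorder for dilute spinor Bose gases

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine to second order the ground state energy per unit volume of a dilute Bose gas with internal degrees of freedom, in the thermodynamic limit. The interaction is any non-negative, radial, compactly supported and integrable matrix-valued potential. We also show that, among the mean-field minimizers, the ground state locally selects those with the smallest Lee-Huang-Yang energy. For spin 2, this proves the order by disorder predicted in [SSZ, TBDV]. For mixtures, it gives the second order coefficient, previously known only for soft potentials.

## 1 Introduction and main result

We consider bosons with $k$ internal states on the torus $\Lambda_L$ of side $L$. On the $n$-particle sector of the bosonic Fock space over $L^2(\Lambda_L;\mathbb C^k)$, the Hamilton operator is

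$$\mathcal H=\sum_{j=1}^n-\Delta_{x_j}+\sum_{i<j}V^{(ij)}(x_i-x_j).\tag{1.1}$$

Here $V(x)\ge0$ is a matrix on $\mathbb C^k\otimes\mathbb C^k$ commuting with the exchange of the factors, and $V^{(ij)}$ acts on the internal states of particles $i,j$. We assume that $V$ is radial, integrable and compactly supported, and we choose units so that $\operatorname{supp}V\subset B_1(0)$. For a Hermitian $k\times k$ matrix $\mu$, which plays the role of chemical potential and may include Zeeman terms, we study

$$\mathfrak e(t\mu)=\lim_{L\to\infty}L^{-3}\inf\operatorname{spec}\big(\mathcal H-t\,d\Gamma(\mu)\big).\tag{1.2}$$

The density is of order $t$, so the dilute limit is $t\downarrow0$.

Let $\mathsf S=\mathbb C^k\otimes_s\mathbb C^k$ and write $w^2=w\otimes w$. The scattering length is replaced by the matrix $g$ on $\mathsf S$ defined by

$$\langle v,gv\rangle=\min\Big\{\int2|\nabla\varphi|^2+\langle\varphi,V\varphi\rangle\;:\;\varphi-v\in\dot H^1(\mathbb R^3;\mathsf S)\Big\}.\tag{1.3}$$

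For $k=1$, $g=8\pi\mathfrak a$. We assume that $\langle w^2,gw^2\rangle>0$ for $w\neq0$. The mean-field energy is

$$\mathcal E_0(w)=\tfrac12\langle w^2,gw^2\rangle-\langle w,\mu w\rangle,\qquad w\in\mathbb C^k.$$

We denote by $e_0\le0$ its minimum and by $\mathcal M$ the compact set of its minimizers. The second order term in the Taylor expansion of $\mathcal E_0(w+v)$ is $q_w(v)=\langle v,A_wv\rangle+\operatorname{Re}\langle B_w,v^2\rangle$, where

$$\langle v,A_wv\rangle=\tfrac12\big\langle w\otimes v+v\otimes w,\;g(w\otimes v+v\otimes w)\big\rangle-\langle v,\mu v\rangle,\qquad B_w=gw^2.$$

For annihilation operators $a=(a_1,\dots,a_k)$, let $E(s,A,B)$ be the ground state energy of

$$h(s,A,B)=a^*(s+A)a+\operatorname{Re}\langle B,a\otimes a\rangle,\tag{1.4}$$

where $\operatorname{Re}X=(X+X^*)/2$. Bogoliubov theory assigns to $w\in\mathcal M$ the zero-point energy

$$\mathcal E_1(w)=\int\Big[E(p^2,A_w,B_w)+\frac{|B_w|^2}{4p^2}\Big]\frac{dp}{(2\pi)^3}.\tag{1.5}$$

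This function is continuous on $\mathcal M$ by Lemma 2.2 below. We denote by $e_1$ its minimum and by $\mathcal M_*\subset\mathcal M$ the set where the minimum is attained.

For $k=1$, (1.5) is the correction found by Lee-Huang-Yang [LHY]. It was computed for mixtures by Larsen [La], and for spinor gases in [SSZ, TBDV, UKU]. For spin 2 it has a qualitative effect. In the nematic phase, $\mathcal M$ contains a continuum of states that are not related by any symmetry of $\mathcal H$. Song-Semenoff-Zhou [SSZ] and Turner-Barnett-Demler-Vishwanath [TBDV] predicted that the zero-point energy removes this degeneracy, a mechanism known as order by disorder.

The rigorous theory is well developed for $k=1$. The leading order is due to Dyson [Dy] and Lieb-Yngvason [LY]. The second order was obtained as an upper bound by Yau-Yin [YY] and Basti-Cenatiempo-Schlein [BCS], and as a lower bound by Fournais-Solovej [FS1, FS2]. Recent work covers hard cores and more general potentials [BBCOS1, BBCOS2, RT], and a third order upper bound [BOSS].

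Less is known for $k>1$. Mixtures in the Gross-Pitaevskii and mean-field regimes were studied in [MNO]. The closest result to ours is due to Olivieri [O]. For two species in the thermodynamic limit, he obtains the order of the second term for integrable potentials, and its coefficient for soft potentials. We are not aware of a second order result for interactions that exchange spin.

In this paper we prove the second order formula for every $k$, with no restriction on the strength of $V$ or on the structure of $\mathcal M$.

**Theorem 1.1.** *Under the assumptions above, as $t\downarrow0$,*

$$\mathfrak e(t\mu)=e_0t^2+e_1t^{5/2}+o(t^{5/2}).\tag{1.6}$$

To describe the ground state, let $b_x=(b_{x,1},\dots,b_{x,k})$ be the annihilation field. For a box $Q$ and $z\in\mathbb C^k$, let $|z\rangle$ be the coherent state of the $k$ modes that are constant on $Q$, with $|Q|^{-1}\int_Qb_x\,dx\,|z\rangle=z|z\rangle$. For $\delta>0$ we set

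$$\Pi_Q^\delta=\Big(\frac{|Q|}{\pi}\Big)^k\int_{\operatorname{dist}(z/\sqrt t,\,\mathcal M_*)>\delta}|z\rangle\langle z|\,dz.$$

Then $0\le\Pi_Q^\delta\le1$. Its expectation is the probability that the rescaled condensate spinor in $Q$ is farther than $\delta$ from $\mathcal M_*$. Let $\ell_t=t^{-1/2}(\log t)^2$.

**Theorem 1.2.** *Let $\Psi_{L,t}$ be ground states of $\mathcal H-t\,d\Gamma(\mu)$, or any normalized states whose energy per unit volume, as $L\to\infty$, is at most $\mathfrak e(t\mu)+o(t^{5/2})$. Divide $\Lambda_L$ into cubes $Q$ of side $\ell\in[\ell_t,2\ell_t]$. Then, for every $\delta>0$,*

$$\lim_{t\downarrow0}\limsup_{L\to\infty}\frac{\ell^3}{L^3}\sum_Q\langle\Psi_{L,t},\Pi_Q^\delta\Psi_{L,t}\rangle=0.$$

In the main examples, everything is explicit. We write $e$ for the canonical ground state energy per unit volume and set $c_*=2\sqrt2/(15\pi^2)$. For spinor gases, $V=\sum_FV_FP_F$, where $P_F$ projects onto total spin $F$. We let $g_F>0$ be $8\pi$ times the scattering length of $V_F$, for $F$ even.

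**Corollary 1.3.** *The following expansions hold up to $o(\rho^{5/2})$, as the total density $\rho$ tends to zero.*

*i) Mixtures. Let species $i,j$ interact through a scalar potential with scattering length $g_{ij}/8\pi$, and let the matrix $(g_{ij})$ be positive definite. For fixed ratios $\rho_i/\rho>0$,*

$$e(\rho_1,\dots,\rho_k)=\frac12\sum_{i,j}g_{ij}\rho_i\rho_j+c_*\operatorname{tr}\mathsf B^{5/2},\qquad\mathsf B_{ij}=g_{ij}\sqrt{\rho_i\rho_j}.$$

*ii) Spin 1. If $g_2\le g_0$, then $e(\rho)=\frac12g_2\rho^2+c_*(g_2\rho)^{5/2}$. If $g_2>g_0$, then*

$$e(\rho)=\frac{g_0+2g_2}{6}\rho^2+c_*\rho^{5/2}\Big[\Big(\frac{g_0+2g_2}3\Big)^{5/2}+2\Big(\frac{g_2-g_0}3\Big)^{5/2}\Big].$$

*iii) Spin 2. Identify $\mathbb C^5$ with the symmetric traceless $3\times3$ matrices and let*

$$c_0=\frac{7g_0+10g_2+18g_4}{35},\qquad c_1=\frac{g_4-g_2}7,\qquad c_2=\frac{10g_2-7g_0-3g_4}{35}.$$

*In the nematic phase $c_2>0$, $c_2+4c_1>0$, we have*

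$$e(\rho)=\frac{c_0}2\rho^2+c_*\rho^{5/2}\cdot\begin{cases}c_0^{5/2}+2c_2^{5/2}+2(c_2+3c_1)^{5/2}&\text{if }c_1>0,\\[2pt] c_0^{5/2}+c_2^{5/2}+2(c_2+c_1)^{5/2}+(c_2+4c_1)^{5/2}&\text{if }c_1<0.\end{cases}$$

*Theorem 1.2 applies to canonical ground states, with $t=\rho$ and $\mu=c_0$. Up to a phase, $\mathcal M$ consists of all real matrices of norm one. Up to phases and rotations, $\mathcal M_*$ contains only the uniaxial state $\operatorname{diag}(2,-1,-1)/\sqrt6$ if $c_1>0$, and only the square biaxial state $\operatorname{diag}(1,-1,0)/\sqrt2$ if $c_1<0$.*

*Remark:* Theorem 1.2 concerns cubes that exceed the healing length by a logarithmic factor. It does not assert long-range order. We do not treat hard cores or unequal masses.

The theorems follow from an upper and a lower bound, which we state next.

**Proposition 1.4.** *Let $w\in\mathcal M$ and $\delta>0$. For $t$ small enough, and then $L$ large enough, there is a normalized $\Psi$ with*

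$$L^{-3}\langle\Psi,(\mathcal H-t\,d\Gamma(\mu))\Psi\rangle\le e_0t^2+(\mathcal E_1(w)+\delta)\,t^{5/2}.$$

*Moreover, $|L^{-3}\langle\Psi,d\Gamma(\mu')\Psi\rangle-t\langle w,\mu'w\rangle|\le C_\delta\|\mu'\|t^{3/2}$ for every matrix $\mu'$.*

For a box $Q$, let $\mathcal H_Q$ be the operator (1.1) on $Q$ with Neumann boundary conditions.

**Proposition 1.5.** *For every $\delta>0$ there is $c_\delta>0$ such that, for cubes $Q$ of side $\ell\in[\ell_t,2\ell_t]$,*

$$\mathcal H_Q-t\,d\Gamma(\mu)\ge|Q|\Big[e_0t^2+\big(e_1-o(1)+c_\delta\Pi_Q^\delta\big)t^{5/2}\Big].$$

*Proof of Theorems 1.1 and 1.2.* Since $V\ge0$, Neumann bracketing gives $\mathcal H\ge\sum_Q\mathcal H_Q$. Summing Prop. 1.5 over the cubes gives the lower bound in (1.6). Prop. 1.4 with $w\in\mathcal M_*$ gives the upper bound. Keeping the terms $\Pi_Q^\delta$ in the sum and comparing with (1.6), we obtain Theorem 1.2. ∎

The proof of Prop. 1.4, in Sections 2 and 3, rests on the main idea of [BCS]. One applies to a quasi-free state the exponential of a cubic expression in creation operators, with an exclusion rule that makes its expectations computable. The cubic term creates two fast particles and a slow one, as in [YY]. Without it, the energy would have an error of order $t^{5/2}$ depending on $w$, which would hide the selection. Our cubic kernel is matrix-valued, and we impose the exclusion in position space, with at most one triple per cell. The exponential then factorizes, and we can work directly in the thermodynamic limit. Local cutoffs of a different form appear in [BOSS, BOS].

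Prop. 1.5 is proved in Sections 4 and 5, where the same triples enter through a completion of the square. This technique comes from [BFS, FS1]; see also [Br], and [HHNST] for Neumann boxes. Section 6 contains the proof of Corollary 1.3, and Appendix A an a priori bound on condensation.

## 2 Setting and trial state

Let $f(x)v$ be the minimizer in (1.3), so that $f(x)$ is a radial matrix on $\mathsf S$. We set $\omega=1-f$, $W=Vf$, and

$$g_V=\int f^*Vf,\qquad g_K=2\int\nabla\omega^*\cdot\nabla\omega,\qquad\text{so that}\quad g=g_V+g_K.$$

**Lemma 2.1.** *We have $\|f(x)\|\le1$, $-2\Delta\omega=W$, $\int W^*\omega=g_K$ and $\int W=g$. The Fourier transform $\widehat W$ is bounded and $\widehat W(p)=g+O(p^2)$. Summing over $p\in(2\pi/L)\mathbb Z^3\setminus\{0\}$, we have, for $|x|\le1$,*

$$\frac1{L^3}\sum_p\frac{\widehat W(p)e^{ipx}}{2p^2}=\omega(x)+O(L^{-1}),\qquad\frac1{L^3}\sum_p\frac{\widehat W(p)^*\widehat W(p)}{2p^2}=g_K+O(L^{-1}).\tag{2.1}$$

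*Proof.* Replacing $\varphi$ by $\varphi\min\{1,|v|/|\varphi|\}$ increases neither term in (1.3). By uniqueness of the minimizer, $\|f\|\le1$. The Euler-Lagrange equation is $-2\Delta\omega=W$. Testing it with $\omega$ gives $g_K=\int W^*\omega$, hence $g=\int(\omega+f)^*W=\int W$. The claims on $\widehat W$ hold because $W$ is integrable, even and compactly supported.

For (2.1), write $p^{-2}=\int_0^\infty e^{-sp^2}ds$. Times $s\ge L^2$ contribute $O(L^{-1})$, both on the torus (where $p=0$ is omitted) and in $\mathbb R^3$. For $s\le L^2$, expand the heat kernel in images. The non-trivial images and the omitted zero mode contribute $O(L^{-1})$. ∎

Next we collect some properties of (1.4). We identify $B\in\mathsf S$ with a symmetric matrix.

**Lemma 2.2.** *Let $A,B$ vary in a bounded set and assume that $s|v|^2+\langle v,Av\rangle+\operatorname{Re}\langle B,v^2\rangle$ is positive definite. There is a Bogoliubov transformation $a=\gamma\alpha+\sigma\alpha^*$, with $\sigma$ symmetric and $\gamma=(1+\sigma\sigma^*)^{1/2}$, such that $h(s,A,B)=E+\alpha^*\mathsf e\,\alpha$. Here $E,\sigma,\mathsf e$ depend continuously on $(s,A,B)$. For large $s$,*

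$$|\sigma|\le C|B|/s,\qquad|\sigma+B/2s|\le Cs^{-2},\qquad\mathsf e\le s+C.$$

*Whenever $|s-p^2|\le1$,*

$$\Big|E(s,A,B)+\frac{|B|^2}{4p^2}\Big|\le\frac{C}{p^2(1+p^2)}.\tag{2.2}$$

*Proof.* A positive definite quadratic Hamiltonian has a unique ground state, which depends continuously on the coefficients. It has the form $\exp(\frac12\sum\tau_{ij}a_i^*a_j^*)\Omega$ with $\tau$ symmetric and $\|\tau\|<1$. We take $\gamma=(1-\tau\bar\tau)^{-1/2}$ and $\sigma=\gamma\tau$. The eigenvalue equation reads

$$(s+A)\tau+\tau(s+A)^T+B+\tau\bar B\tau=0,\qquad E=\tfrac12\operatorname{tr}\bar B\tau.$$

For large $s$, it implies first $|\tau|\le C|B|/s$ and then $\tau=-B/2s+O(s^{-2})$. This gives the bounds on $\sigma$ and $\mathsf e$, and (2.2) for large $p$. For bounded $p$, we use $-\frac12\operatorname{tr}(s+A)\le E\le0$, where the lower bound holds because the Weyl quantization of a positive quadratic form is positive. ∎

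We now construct the trial state. Fix $w\in\mathcal M$, $z=\sqrt t\,w$ and $\eta,\varepsilon\in(0,1)$. Limits are taken in the order $L\to\infty$, $t\to0$, $\varepsilon\to0$, $\eta\to0$. In Sections 2 and 3, constants $C$ may depend on $\eta$, while $C_\varepsilon$ and $o(\cdot)$ may also depend on $\varepsilon$.

We use the real Fourier basis on $\Lambda_L$. In the mode with momentum $p$, we apply Lemma 2.2 to

$$h\big(p^2+\eta t,\,tA_w,\,\widehat W(p)z^2\big)=t\,h\big(p^2/t+\eta,\,A_w,\,\widehat W(p)w^2\big).\tag{2.3}$$

Since $q_w\ge0$ and $\widehat W(p)-g=O(p^2)$, the quadratic form associated with the last operator $h$ is at least $(p^2/2t+\eta)|v|^2$. Let $E_p,\gamma_p,\sigma_p,\mathsf e_p$ be the quantities associated with (2.3). Using compactness for $p^2\le Ct$, we find

$$|\gamma_p-1|+|\sigma_p|\le\frac{Ct}{p^2+t},\qquad\Big|\sigma_p+\frac{\widehat W(p)z^2}{2p^2}\Big|\le\frac{Ct^2}{p^2(p^2+t)},\qquad\mathsf e_p\le p^2+Ct.\tag{2.4}$$

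Let $\mathcal W$ be the Weyl operator and $T$ the Bogoliubov transformation such that conjugation with $\mathcal WT$ turns $b_x$ into $z+a_x$, with

$$a_x=\alpha_x+r_x,\qquad r_x=\int(\check\gamma-\delta)(x-y)\,\alpha_y\,dy+\int\check\sigma(x-y)\,\alpha_y^*\,dy.$$

Here $\alpha_x$ denotes the annihilation field after conjugation, with vacuum $\Omega$. By (2.4) and (2.1),

$$\|\check\gamma-\delta\|_2+\|\check\sigma\|_2\le Ct^{3/4},\qquad|\check\sigma(x)+\omega(x)z^2|\le Ct^{3/2}\quad\text{for }|x|\le1.\tag{2.5}$$

As $t\to0$, the function $p\mapsto\sigma_{\sqrt tp}$ converges in $L^2(\mathbb R^3)$, by (2.4) and dominated convergence. We can therefore choose a matrix-valued $\nu\in C_c^\infty(\mathbb R^3)$, independent of $t$, such that $\nu_t(x)=t^{3/2}\nu(\sqrt tx)$ satisfies

$$\|\check\sigma(\cdot-y)-\nu_t\|_2\le(\varepsilon+o(1))\,t^{3/4}\qquad\text{for }|y|\le1.\tag{2.6}$$

We define creation operators with values in $\mathbb C^k$ and $\mathsf S$, respectively, by

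$$\nu_X^*=\int\nu_t(X-y)\,\alpha_y^*\,dy,\qquad\tilde\phi_X=z\otimes\nu_X^*+\nu_X^*\otimes z.$$

Let $\omega_\varepsilon$ be $\omega$ times a smooth radial cutoff with compact support, chosen so that $\omega_\varepsilon=\omega$ on $B_1(0)$ and $2\int\nabla\omega_\varepsilon^*\cdot\nabla\omega_\varepsilon\le g_K+\varepsilon$.

We divide $\Lambda_L$ into cubic cells $\mathcal C$ with side between $Dt^{-1/2}$ and $2Dt^{-1/2}$. If $D=D(\varepsilon)$ is large, we can find smooth functions $0\le\theta_{\mathcal C}\le1$ with the following properties:

- $\theta_{\mathcal C}=1$ on a set $\mathcal C^\circ$ with $|\mathcal C\setminus\mathcal C^\circ|\le\varepsilon|\mathcal C|$;
- $|\nabla\theta_{\mathcal C}|\le C_\varepsilon\sqrt t$;
- the support of $\theta_{\mathcal C}$ is so far inside $\mathcal C$ that the operator (2.7) only creates particles in the interior of $\mathcal C$.

With $X=(x+y)/2$, we set

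$$\mathcal A_{\mathcal C}=-\frac12\iint dx\,dy\;\theta_{\mathcal C}(X)\sum_{i,j}\alpha_{x,i}^*\alpha_{y,j}^*\big[\omega_\varepsilon(x-y)\tilde\phi_X\big]_{ij}.\tag{2.7}$$

Let $\Theta_{\mathcal C}$ be the projection onto states with no particle in $\mathcal C$. The operators $\mathcal A_{\mathcal C}\Theta_{\mathcal C}$ commute and have square zero. Our trial state is

$$\Psi=\mathcal WT\xi,\qquad\xi=Z^{-1}\exp\Big(\sum_{\mathcal C}\mathcal A_{\mathcal C}\Theta_{\mathcal C}\Big)\Omega=Z^{-1}\bigotimes_{\mathcal C}(1+\mathcal A_{\mathcal C})\Omega_{\mathcal C},\tag{2.8}$$

where $Z$ normalizes $\xi$.

**Lemma 2.3.** *Let $\alpha^\sharp$ stand for $\alpha$ or $\alpha^*$. For $u,u'\in L^2(\Lambda_L;\mathbb C^k)$,*

$$\|\alpha^\sharp(u)\xi\|\le C\|u\|,\qquad\|\alpha^\sharp(u)\alpha^\sharp(u')\xi\|\le C\|u\|\|u'\|,\qquad\|\alpha^\sharp(u)\alpha_x\xi\|\le C\|u\|\|\alpha_x\xi\|.$$

*Moreover, $\|\mathcal A_{\mathcal C}\Omega\|^2\le C_\varepsilon t$, $\|\alpha_x\xi\|^2\le C_\varepsilon t^{5/2}$ and $\|\alpha(u)\xi\|^2\le C_\varepsilon t\|u\|^2$.*

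*Proof.* The vector $\xi$, and each component of $\alpha_x\xi$, is a product over cells. Each factor has at most three particles, and its particle number is fixed modulo three.

Decompose $\alpha^\sharp(u)=\sum_{\mathcal C}\alpha^\sharp(u1_{\mathcal C})$. Terms from different cells commute and have zero expectation. In the expansion of the squared norms, only terms in which no cell occurs exactly once survive. Each of them is bounded by a constant times the product of the local $L^2$-norms. The first three bounds follow by Cauchy-Schwarz.

Since $|z|^2\|\nu_t\|_2^2\le Ct^{5/2}$, the density of $\mathcal A_{\mathcal C}\Omega$ is bounded by $C_\varepsilon t^{5/2}$. With $|\mathcal C|\le C_\varepsilon t^{-3/2}$, this gives the bounds on $\alpha_x\xi$ and $\mathcal A_{\mathcal C}\Omega$. Finally, $\|\alpha(u)\xi\|^2\le3\sum_{\mathcal C}\|u1_{\mathcal C}\|^2\|\mathcal A_{\mathcal C}\Omega\|^2$. ∎

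## 3 Energy of the trial state

In this section we prove Prop. 1.4. We have $\langle\xi,a_x\xi\rangle=0$ and, by Lemma 2.3 and (2.5), $\|a_x\xi\|^2\le Ct^{3/2}$. This proves the claim on $d\Gamma(\mu')$.

To compute the energy, we introduce

$$\phi_x=z\otimes a_x+a_x\otimes z,\qquad D_{x,y}=z\otimes a_y+a_x\otimes z+a_x\otimes a_y+\omega(x-y)z^2,$$

so that $(z+a_x)\otimes(z+a_y)=f(x-y)z^2+D_{x,y}$. We insert this into the potential energy and use Lemma 2.1. The terms linear in $a$, apart from those inside $D^*VD$, cancel because $w$ is a critical point of $\mathcal E_0$. After conjugation, $\mathcal H-t\,d\Gamma(\mu)$ therefore equals

$$L^3\big[e_0t^2+\tfrac12\langle z^2,g_Kz^2\rangle\big]+\sum_ph\big(p^2,tA_w,\widehat W(p)z^2\big)+\frac12\iint D_{x,y}^*V(x-y)D_{x,y}-\frac12\int\phi_x^*g\phi_x.$$

Increasing $p^2$ to $p^2+\eta t$ and using (2.4), we bound the sum over $p$ by $\sum_pE_p+d\Gamma(-\Delta+Ct)$, where $d\Gamma$ refers to the field $\alpha$. By (2.1), (2.2) and dominated convergence,

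$$\lim_{L\to\infty}L^{-3}\sum_pE_p+\tfrac12\langle z^2,g_Kz^2\rangle=t^{5/2}\big(\mathcal E_1^\eta(w)+o(1)\big).$$

Here $\mathcal E_1^\eta$ is (1.5) with $p^2+\eta$ as the first argument of $E$. By (2.2), $\mathcal E_1^\eta(w)\to\mathcal E_1(w)$ as $\eta\to0$. It remains to show that

$$\Big\langle\xi,\Big[d\Gamma(-\Delta+Ct)+\frac12\iint D^*VD-\frac12\int\phi^*g\phi\Big]\xi\Big\rangle\le L^3t^{5/2}\big(C\varepsilon+o(1)\big).\tag{3.1}$$

We define a matrix $S\ge0$ on $\mathsf S$, independent of $X$, by $\operatorname{tr}SG=\langle\tilde\phi_X\Omega,G\tilde\phi_X\Omega\rangle$. It satisfies $\operatorname{tr}S\le Ct^{5/2}$.

We start with the kinetic energy. The operator $d\Gamma(Ct)$ contributes at most $C_\varepsilon t^{7/2}L^3$. Write $\mathcal A_{\mathcal C}\Omega=\frac12\int F(x,y,y')\,\alpha_x^*\alpha_y^*\alpha_{y'}^*\Omega$, with internal indices suppressed. The kernel $F$ is symmetric in the first two particles, so the kinetic energy of $\mathcal A_{\mathcal C}\Omega$ is $\frac12\|\nabla F\|_2^2$ plus terms in which the third particle is exchanged.

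In the exchange terms, $x,y,y'$ are within a bounded distance of each other. Since $|\nu_t|\le C_\varepsilon t^{3/2}$, these terms are at most $C_\varepsilon t^4|\mathcal C|$. In $\nabla F$, a derivative falling on $\theta_{\mathcal C}$ or on $\nu_t$ gains a factor $\sqrt t$. The two derivatives falling on $\omega_\varepsilon$ give

$$L^{-3}\langle\xi,d\Gamma(-\Delta+Ct)\xi\rangle\le\tfrac12\operatorname{tr}S(g_K+\varepsilon)+o(t^{5/2}).\tag{3.2}$$

Next, let $|x-y|\le1$ and $X=(x+y)/2$. In $a_x\otimes a_y$, we move $\alpha_x$ to the right of $r_y$, which produces the commutator $\check\sigma(x-y)$. By (2.5) and Lemma 2.3,

$$\big\|\big(a_x\otimes a_y+\omega(x-y)z^2-\alpha_x\otimes\alpha_y\big)\xi\big\|\le Ct^{3/2}+C_\varepsilon t^2.$$

The annihilation part of $a_x$ gives a vector of norm at most $C_\varepsilon t^{5/4}$ when applied to $\xi$. With (2.6), we obtain $\|(a_x-\nu_X^*)\xi\|\le t^{3/4}(C\varepsilon+o(1))$, and the same for $a_y$ and $a_X$. Up to errors of norm $t^{5/4}(C\varepsilon+o(1))$, we thus have

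$$D_{x,y}\xi\simeq(\tilde\phi_X+\alpha_x\otimes\alpha_y)\xi,\qquad\phi_X\xi\simeq\tilde\phi_X\xi.\tag{3.3}$$

From (2.7),

$$\alpha_x\otimes\alpha_y\,\mathcal A_{\mathcal C}\Omega=-\theta_{\mathcal C}(X)\,\omega(x-y)\tilde\phi_X\Omega+O(C_\varepsilon t^2),$$

where the error collects the contractions of $\alpha_x$ or $\alpha_y$ with $\nu^*$. In particular, the vectors in (3.3) have norm at most $Ct^{5/4}$. The points $X\notin\bigcup\mathcal C^\circ$ therefore contribute at most $C\varepsilon t^{5/2}L^3$ to (3.1).

For $X\in\mathcal C^\circ$, let $\xi'$ be the normalized product over all other cells. Since $\|\mathcal A_{\mathcal C}\Omega\|\to0$, we obtain, with the same accuracy as in (3.3),

$$D_{x,y}\xi\simeq f(x-y)\,\tilde\phi_X\Omega_{\mathcal C}\otimes\xi',\qquad\phi_X\xi\simeq\tilde\phi_X\Omega_{\mathcal C}\otimes\xi'.$$

The last two terms in (3.1) are thus bounded, per unit volume, by $\frac12\operatorname{tr}S(g_V-g)+t^{5/2}(C\varepsilon+o(1))$. Since $g_V-g=-g_K$, the main term cancels against (3.2). This proves (3.1) and Prop. 1.4. ∎

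## 4 Completion of the square

Let $Q$ be a rectangular box with sides in $[\ell,2\ell]$, with $\ell$ large. Let $u_p$ be its real Neumann eigenfunctions, with eigenvalues $p^2$ and $|u_p|\le C\ell^{-3/2}$. We write $b_x=\sum_pu_p(x)b_p$ and, from now on, $a_p=b_p$ for $p\ne0$. Vectors built from finitely many $u_p$ form a form core (truncate the modulus of a wave function and take Fejér means), and we work with such vectors.

For $\kappa\ge1/\ell$, we split the non-zero momenta into

$$P_L=\{0<|p|\le\kappa\},\qquad P_H=\{|p|>\kappa\}.$$

The corresponding fields are $a_x^L,a_x^H$, the number operators are $\mathcal N_L,\mathcal N_H$, and $\mathcal N_+=\mathcal N_L+\mathcal N_H$. We denote by $\mathcal H_Q(z)\ge0$ the operator obtained from the normal ordered form of $\mathcal H_Q$ by setting $b_x=z+a_x^L+a_x^H$.

**Lemma 4.1.** *Let $1/\ell\le\kappa\le1$ and $m^2\le\kappa^2/2$, with $t/m^2$ small enough. Let $\vartheta^2:=\kappa^3(M+1)\le t$ and $|z|^2\le C_0t$. Let $\psi$ be normalized, with $\mathcal N_L\le M$ and $\mathcal N_+\le C_0t\ell^3$. Then, with $\phi_p=z\otimes a_p+a_p\otimes z$ and expectations taken in $\psi$,*

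$$\begin{aligned}\langle\mathcal H_Q(z)\rangle\ge\;&\frac{|Q|}2\langle z^2,gz^2\rangle+\frac{m^2}2\langle\mathcal N_H\rangle-\mathcal R\\&+\sum_{p\in P_L}\Big\langle p^2a_p^*a_p+\tfrac12\phi_p^*g\phi_p+\operatorname{Re}\langle gz^2,a_p\otimes a_p\rangle+\frac{|gz^2|^2}{4p^2}\Big\rangle,\end{aligned}$$

*where*

$$\mathcal R\le Ct^2\ell^3\Big[\frac{\log\ell}\ell+\frac{m^2}\kappa+\kappa^2+\frac{\kappa\vartheta}{\sqrt t}\Big]+C\sqrt t\,\vartheta\,\langle\mathcal N_L\rangle.$$

*Proof.* We set

$$b_x^L=z+a_x^L,\qquad\phi_x^L=z\otimes a_x^L+a_x^L\otimes z,\qquad\Phi_x=z^2+\phi_x^L.$$

On vectors with $\mathcal N_L\le M+2$, the operators $a_x^L$ and $a_x^{L*}$ are bounded by $C\vartheta\le C\sqrt t$. In particular, $\|\Phi_x\psi\|\le Ct$.

Let $d(x)=\operatorname{dist}(x,\partial Q)$ and $Q'=\{d(x)\ge2\}$. Since $W$ is radial,

$$\int W(x-y)u_p(y)\,dy=\widehat W(p)u_p(x)\qquad\text{for }x\in Q'.$$

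We discard the interaction for $x\notin Q'$. For $x\in Q'$, we use the positivity of $V(x-y)$ on the vector $(b_x\otimes b_y-f(x-y)\Phi_x)\psi$. The potential energy is then at least

$$\operatorname{Re}\sum_p\int_{Q'}u_p(x)\big\langle\widehat W(p)\Phi_x\psi,\,b_x\otimes b_p\psi\big\rangle\,dx-\frac12\int_{Q'}\langle\Phi_x\psi,g_V\Phi_x\psi\rangle\,dx,\tag{4.1}$$

where $b_0=|Q|^{1/2}z$.

For $|p|\le\kappa$, we replace $\widehat W(p)$ by $g$. Since $\int\|b_x\psi\|^2\le Ct\ell^3$, Cauchy-Schwarz bounds the error by $C\cdot t\ell^{3/2}\cdot\kappa^2\vartheta\cdot(t\ell^3)^{1/2}\le Ct^2\ell^3\kappa^2$. Splitting $b_x=b_x^L+a_x^H$, we write the first term in (4.1) as $\mathrm I_0+\mathrm I_1+\mathrm I_2$, according to the number of high momentum operators. In particular,

$$\mathrm I_0=\operatorname{Re}\int_{Q'}\langle g\Phi_x\psi,b_x^L\otimes b_x^L\psi\rangle\,dx.$$

We first consider $\mathrm I_1$. Let $\pi_H$ be the projection onto the span of the $u_p$ with $p\in P_H$, acting in the variable $x$. Moving $b_x^L$ to the left side of the inner product, we find

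$$|\mathrm I_1|\le C\langle\mathcal N_H\rangle^{1/2}\,\big\|\pi_H\big(1_{Q'}\,b^{L*}\otimes\Phi\,\psi\big)\big\|_{L^2(Q)}.$$

We decompose

$$b_x^{L*}\otimes\Phi_x=\big[\bar z\otimes\Phi_x+a_x^{L*}\otimes z^2\big]+a_x^{L*}\otimes\phi_x^L.$$

The bracket is annihilated by $\pi_H$. In its contribution, we can thus replace $1_{Q'}$ by $-1_{Q\setminus Q'}$, obtaining a squared norm at most $Ct^3\ell^2$. The last term has squared norm at most $Ct\vartheta^2\langle\mathcal N_L\rangle$. Since $t\le m^2$,

$$|\mathrm I_1|\le\frac{m^2}4\langle\mathcal N_H\rangle+Ct^2\ell^2+C\vartheta^2\langle\mathcal N_L\rangle.\tag{4.2}$$

Next, we write $\mathrm I_2=\operatorname{Re}\sum_{p\in P_H}\langle\mathcal C_p\psi,a_p\psi\rangle$, with

$$\mathcal C_{p,j}=\sum_i\int_{Q'}u_p(x)\,a_{x,i}^{H*}\big[\widehat W(p)\Phi_x\big]_{ij}\,dx.$$

For $p\in P_H$ we have $p^2-m^2\ge p^2/2$. Completing the square,

$$\sum_{p\in P_H}(p^2-m^2)\|a_p\psi\|^2+\mathrm I_2\ge-\sum_{p\in P_H}\frac{\|\mathcal C_p\psi\|^2}{4(p^2-m^2)}.\tag{4.3}$$

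Expand $\Phi_x=\sum_{|q|\le\kappa}u_q(x)\Phi_q$ and let $F_{pq}=\pi_H(1_{Q'}u_pu_q)$. The operators $\Phi_q$ commute with $a^H$ and $a^{H*}$. Normal ordering the high momentum operators gives

$$\|\mathcal C_p\psi\|^2\le\int_{Q'}u_p(x)^2\|\widehat W(p)\Phi_x\psi\|^2dx+C\sum_{q,q'}\|a(F_{pq'})\Phi_q\psi\|\,\|a(F_{pq})\Phi_{q'}\psi\|.\tag{4.4}$$

By Parseval's identity, $\sum_p\|a(F_{pq})\zeta\|^2\le C\ell^{-3}\langle\zeta,\mathcal N_H\zeta\rangle$. The last term in (4.4) therefore contributes to the sum in (4.3) at most

$$\frac C{\kappa^2\ell^3}\Big(\sum_q\|\mathcal N_H^{1/2}\Phi_q\psi\|\Big)^2\le\frac C{\kappa^2}\big(t+\sqrt t\,\vartheta\big)^2\langle\mathcal N_H\rangle\le\frac{m^2}4\langle\mathcal N_H\rangle.$$

The first term in (4.4) combines with the last term in (4.1). To evaluate it, we claim that, for $x\in Q'$,

$$\sum_{p\neq0}u_p(x)^2\,\frac{\widehat W(p)^*\widehat W(p)}{2p^2}=g_K+O(d(x)^{-1}).$$

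The left side is half the time integral of the Neumann heat kernel, with the zero mode removed, tested against $W(x-\cdot)$ on both sides. The claim follows as in the proof of (2.1). The non-trivial images are now at distance at least $d(x)$, and only boundedly many are closer than $\ell$.

Let $\gamma_L(x)=\sum_{p\in P_L}u_p(x)^2/2p^2\le C\kappa$. Using $\ell^{-3}\sum_{p\in P_H}|p|^{-4}\le C/\kappa$, we conclude that

$$g_V+\sum_{p\in P_H}u_p(x)^2\,\frac{\widehat W(p)^*\widehat W(p)}{2(p^2-m^2)}=g-\gamma_L(x)g^2+O\Big(\frac1{d(x)}+\frac{m^2}\kappa+\kappa^3\Big).$$

Since $\|\Phi_x\psi\|\le Ct$ and $\int_{Q'}d(x)^{-1}dx\le C\ell^2\log\ell$, the error can be included in $\mathcal R$.

Besides the kinetic energy on $P_L$ and $\frac12m^2\langle\mathcal N_H\rangle$, we are left with

$$\int_{Q'}\Big[\operatorname{Re}\langle g\Phi_x\psi,b_x^L\otimes b_x^L\psi\rangle-\tfrac12\langle\Phi_x\psi,g\Phi_x\psi\rangle+\tfrac12\gamma_L(x)\|g\Phi_x\psi\|^2\Big]dx.$$

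We extend the integral to $Q$, at a cost $Ct^2\ell^2$. In the last term we replace $\Phi_x$ by $z^2$, at a cost $C\ell^3\kappa t^{3/2}\vartheta$. This term then equals $\sum_{p\in P_L}|gz^2|^2/4p^2$.

Since $b_x^L\otimes b_x^L=\Phi_x+a_x^L\otimes a_x^L$, the first two terms add up to

$$\tfrac12\langle\Phi_x\psi,g\Phi_x\psi\rangle+\operatorname{Re}\langle g\Phi_x\psi,a_x^L\otimes a_x^L\psi\rangle.$$

After integration, the part linear in $a^L$ vanishes and the cubic part is bounded by $C\sqrt t\,\vartheta\langle\mathcal N_L\rangle$. The constant and quadratic parts are those in the statement. ∎

## 5 Lower bound in Neumann boxes

In this section we prove Prop. 1.5. Let

$$\mathcal G=\mathcal H_Q-t\,d\Gamma(\mu),\qquad\mathcal G(z)=\mathcal H_Q(z)-t|Q|\langle z,\mu z\rangle-t\sum_{p\neq0}a_p^*\mu a_p.$$

For a vector $\Psi$, let $\psi_z=(|Q|/\pi)^{k/2}\langle z|\Psi\rangle$, a vector in the Fock space of the non-zero modes. Then $\int\|\psi_z\|^2dz=\|\Psi\|^2$. The next lemma is the $c$-number substitution of [LSY].

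**Lemma 5.1.** *Let $t|Q|\ge t^{-1/5}$ and let $\Psi$ be a normalized vector with $n\le C_0t|Q|$ particles. For $C_1$ large enough,*

$$\langle\Psi,\mathcal G\Psi\rangle\ge\int_{|z|^2\le C_1t}\langle\psi_z,\mathcal G(z)\psi_z\rangle\,dz-Ct,\qquad\int_{|z|^2>C_1t}|Q||z|^2\|\psi_z\|^2dz\le Ce^{-ct|Q|}.$$

*Proof.* Under the measure $\|\psi_z\|^2dz$, the variable $|Q||z|^2$ is a mixture of Gamma variables with parameters at most $n+k$. This gives the second bound.

Anti-normal ordering of the zero modes gives the identity

$$\langle\Psi,\mathcal G\Psi\rangle=\int\big\langle\psi_z,(1-\partial+\tfrac12\partial^2)\mathcal G(z)\,\psi_z\big\rangle\,dz,\qquad\partial=|Q|^{-1}\sum_i\partial_{z_i}\partial_{\bar z_i}.$$

Since $V$ is non-negative and integrable, $\partial^2\mathcal G(z)\ge0$ and $\partial\mathcal G(z)\le C(|z|^2+\mathcal N_+/|Q|+t)$. These terms cost at most $Ct$. For $|z|^2>C_1t$, we use $\mathcal H_Q(z)\ge0$ and the second bound. ∎

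We also need an a priori estimate, which is proved in Appendix A.

**Proposition 5.2.** *For every Hermitian $\mu$, cubes $Q$ of side $\ell\in[\ell_t,2\ell_t]$ and $t$ small enough,*

$$\mathcal H_Q-t\,d\Gamma(\mu)\ge|Q|\big(e_0(\mu)t^2-Ct^{9/4}\big)+c\ell^{-2}\mathcal N_+.$$

*Proof of Prop. 1.5.* By compactness, we can choose $c_\delta\in(0,1]$ such that $\mathcal E_1(w)\ge e_1+c_\delta$ for all $w\in\mathcal M$ with $\operatorname{dist}(w,\mathcal M_*)\ge\delta$. We have to show that

$$\mathcal X:=\mathcal G-c_\delta t^{5/2}|Q|\,\Pi_Q^\delta\ge|Q|\big[e_0t^2+(e_1-o(1))t^{5/2}\big].\tag{5.1}$$

Since $\mathcal M_*$ is invariant under phases, $\mathcal X$ conserves the number of particles $n$. Prop. 5.2, applied with $\mu+1$, gives $\mathcal G\ge tn-Ct^2|Q|$. This proves (5.1) for $n>C_0t|Q|$, if $C_0$ is large. From now on, $n\le C_0t|Q|$.

We localize in $\mathcal N_+$, as in [LS]. Let $M=t^{-1/3}$. Let $\chi_1,\chi_2$ be smooth functions of $\mathcal N_+/M$ with $\chi_1^2+\chi_2^2=1$, such that $\mathcal N_+\le M$ on the range of $\chi_1$ and $\mathcal N_+\ge M/2$ on the range of $\chi_2$.

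The only term in $\mathcal X$ that does not commute with $\mathcal N_+$ is the interaction $\mathcal V\ge0$, which changes $\mathcal N_+$ by at most two. By Cauchy-Schwarz,

$$\mathcal X-\sum_i\chi_i\mathcal X\chi_i\ge-CM^{-2}\,\overline{\mathcal V},$$

where $\overline{\mathcal V}$ is the average of $e^{-i\theta\mathcal N_+}\mathcal Ve^{i\theta\mathcal N_+}$ over $\theta$. This conjugation turns $b_x$ into $e^{i\theta}b_x+(1-e^{i\theta})u_0b_0$. Hence

$$\overline{\mathcal V}\le2\mathcal V+Cn^2/|Q|\le2\mathcal X+Ct^2|Q|.$$

Since $M^{-2}t^2=o(t^{5/2})$, it is enough to prove (5.1) on the ranges of $\chi_1$ and $\chi_2$ separately. On the range of $\chi_2$ it follows from Prop. 5.2, because $\ell^{-2}M/|Q|\ge ct^{13/6}|\log t|^{-10}\gg t^{9/4}$.

On the range of $\chi_1$, we apply Lemma 5.1 and then Lemma 4.1, with

$$\kappa=\sqrt t\,(\log t)^2,\qquad m^2=t\,|\log t|.$$

Then $\vartheta\le Ct^{7/12}|\log t|^3$, and therefore $\mathcal R\le o(t^{5/2})|Q|+\ell^{-2}\langle\mathcal N_L\rangle$. The chemical potential on $P_H$ is absorbed by $m^2\mathcal N_H/2$. For $z=\sqrt t\,w$ with $|w|^2\le C_1$, we obtain, on vectors with $\mathcal N_+\le\min\{M,n\}$,

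$$\mathcal G(z)\ge|Q|t^2\mathcal E_0(w)+t\sum_{p\in P_L}\Big[h\Big(\frac{p^2-\ell^{-2}}t,A_w,B_w\Big)+\frac{t|B_w|^2}{4p^2}\Big]-o(t^{5/2})|Q|.\tag{5.2}$$

We distinguish two cases.

Suppose first that $\mathcal E_0(w)\ge e_0+t^{1/8}$. The second term in (5.2) is at least $-Ct(M+|P_L|)\ge-Ct^{2/3}$, while $|Q|t^{17/8}\ge t^{5/8}$. Hence $\mathcal G(z)\ge|Q|(e_0t^2+\frac12t^{17/8})$, which is more than we need.

Suppose now that $\mathcal E_0(w)<e_0+t^{1/8}$. Then

$$2q_w(v)+O(|v|^4)=\mathcal E_0(w+v)+\mathcal E_0(w-v)-2\mathcal E_0(w)\ge-2t^{1/8}.$$

Taking $|v|=t^{1/32}$, we find $q_w(v)\ge-Ct^{1/16}|v|^2$ for all $v$. On the other hand, $(p^2-\ell^{-2})/t\ge c|\log t|^{-4}$ for all $p\ne0$. All oscillators in (5.2) are therefore positive definite. With $K=\ell\sqrt t$, the second term in (5.2), divided by $t^{5/2}|Q|$, is at least

$$\frac1{K^3}\sum_{\substack{p\in(\pi/K)\mathbb N_0^3\\0<|p|\le(\log t)^2}}\Big[E(p^2-K^{-2},A_w,B_w)+\frac{|B_w|^2}{4p^2}\Big].\tag{5.3}$$

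Consider any sequence $t\to0$, with points $w_t$ in this second case converging to some $w$. Then $w\in\mathcal M$ and $K\to\infty$. By (2.2) and dominated convergence, the Riemann sum (5.3) tends to $\mathcal E_1(w)$. By compactness, we conclude that, uniformly for $|z|^2\le C_1t$,

$$\mathcal G(z)\ge|Q|\Big[e_0t^2+\big(e_1-o(1)+c_\delta1_{\{\operatorname{dist}(z/\sqrt t,\mathcal M_*)>\delta\}}\big)t^{5/2}\Big].$$

Integrating over $z$ with Lemma 5.1, and using $t=o(t^{5/2}|Q|)$, we obtain (5.1). ∎

## 6 Mixtures and spinor gases

In this section we prove Corollary 1.3. We use the standard equivalence of ensembles for non-negative interactions of finite range ([R, Sec. 3.5] and [BCS, Appendix A]; the internal index plays no role there). It states that the thermodynamic limits exist, that $e$ is convex, and that

$$e(\rho)=\sup_{\mu'}\big[t\mu'\cdot\rho+\mathfrak e(t\mu')\big].\tag{6.1}$$

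The supremum is over scalar $\mu'$ for spinor gases, and over diagonal $\mu'$ for mixtures.

Write $\rho=t\hat\rho$. For spinor gases, take $\hat\rho=1$ and $\mu=\min_{|w|=1}\langle w^2,gw^2\rangle$. For mixtures, take $\mu_i=\sum_jg_{ij}\hat\rho_j$. In both cases, every $w\in\mathcal M$ has densities $\hat\rho$, and $\mu$ is the unique maximizer of $\mu'\mapsto\mu'\cdot\hat\rho+e_0(\mu')$. We claim that

$$e(\rho)=(\mu\cdot\hat\rho+e_0)\,t^2+e_1t^{5/2}+o(t^{5/2}).\tag{6.2}$$

The lower bound follows by choosing $\mu'=\mu$ in (6.1). For the upper bound, note that the bracket in (6.1), divided by $t^2$, is concave in $\mu'$ and converges to $\mu'\cdot\hat\rho+e_0(\mu')$. Its maximizers therefore tend to $\mu$. We bound $\mathfrak e(t\mu')$ using the state of Prop. 1.4 constructed for $\mu$ and $w\in\mathcal M_*$. This gives (6.2) with additional errors $\delta t^{5/2}+C_\delta|\mu'-\mu|t^{5/2}$, which proves the claim.

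By (6.2), canonical ground states satisfy the hypothesis of Theorem 1.2. It remains to compute $\mathcal E_1$. If $q_w(v)=2\sum_j\beta_j(\operatorname{Re}v_j)^2$ in some orthonormal basis, then (1.5) becomes the usual Lee-Huang-Yang integral,

$$\mathcal E_1(w)=\frac12\sum_j\int\Big[\sqrt{p^4+2\beta_jp^2}-p^2-\beta_j+\frac{\beta_j^2}{2p^2}\Big]\frac{dp}{(2\pi)^3}=c_*\sum_j\beta_j^{5/2}.\tag{6.3}$$

Imaginary parts can be turned into real parts by multiplying basis vectors by $i$. Below we write $v=X+iY$, with $X,Y$ real.

For mixtures, we can take $w_i=\sqrt{\hat\rho_i}$, since $\mathcal E_1$ does not depend on the phases. Then $q_w(v)=2\sum_{i,j}g_{ij}w_iw_jX_iX_j$, which gives i).

For spin 1, in the Cartesian basis,

$$\langle v^2,gv^2\rangle=\frac{g_0+2g_2}3|v|^4+\frac43(g_2-g_0)\big(|X|^2|Y|^2-(X\cdot Y)^2\big).$$

If $g_2>g_0$, the minimizers are real up to a phase. The coefficients $\beta_j$ are then $(g_0+2g_2)/3$ and, twice, $(g_2-g_0)/3$. If $g_2\le g_0$, the minimizers satisfy $gw^2=g_2w^2$. The mode along $w$ then decouples, with $\beta=g_2$, and the other modes have no pairing term and do not contribute. This gives ii).

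For spin 2, let $\mathbf F=(F_1,F_2,F_3)$ be the spin operators. On $\mathsf S$, the operator $\sum_jF_j\otimes F_j$ equals $-6,-3,4$ for total spin $0,2,4$, and $\langle v^2,P_0v^2\rangle=|v\cdot v|^2/5$. Hence

$$\langle v^2,gv^2\rangle=c_0|v|^4+c_1|\langle v,\mathbf Fv\rangle|^2+4c_2\big(|X|^2|Y|^2-(X\cdot Y)^2\big).$$

Choosing the phase of $v$ so that $X\cdot Y=0$, we have $|\langle v,\mathbf Fv\rangle|\le4|X||Y|$. Since $c_2>0$ and $c_2+4c_1>0$, it follows that $\mu=c_0$ and that $\mathcal M$ consists of the real unit vectors, up to a phase.

After a rotation, $w=\operatorname{diag}(y_1,y_2,y_3)$, with $\sum y_j=0$ and $\sum y_j^2=1$. With the real generators $T_j=iF_j$,

$$q_w(v)=2c_0(w\cdot X)^2+2c_1\sum_{j=1}^3(T_jw\cdot Y)^2+2c_2\big(|Y|^2-(w\cdot Y)^2\big).$$

The vectors $T_jw$ are multiples of the three off-diagonal basis matrices. Their squared norms are $x_1=2(y_2-y_3)^2$ and its cyclic permutations $x_2,x_3$. By (6.3),

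$$\mathcal E_1(w)=c_*\Big[c_0^{5/2}+c_2^{5/2}+\sum_{j=1}^3G(x_j)\Big],\qquad G(x)=(c_2+c_1x)^{5/2}.$$

We have $\sum x_j=6$, $\sum x_j^2=18$ and $\varpi:=x_1x_2x_3=4-216(\det w)^2\in[0,4]$. The $x_j$ are thus the roots of $x^3-6x^2+9x=\varpi$. For $0<\varpi<4$ they are distinct, and

$$\frac d{d\varpi}\sum_jG(x_j)=\sum_j\frac{G'(x_j)}{\prod_{i\ne j}(x_j-x_i)}=\frac12G'''(\bar x)$$

for some $\bar x\in(0,4)$. The right side has the sign of $c_1$.

For $c_1>0$, the minimum is therefore attained only at $\varpi=0$, where $(x_j)=(0,3,3)$ and $w$ is uniaxial. For $c_1<0$, it is attained only at $\varpi=4$, where $(x_j)=(4,1,1)$ and $\det w=0$. This gives iii). ∎

## A Proof of Proposition 5.2

We first prove the estimate on small boxes, where the kinetic gap dominates. We then transfer it to $Q$ with overlapping Neumann partitions, in the spirit of [J].

**Lemma A.1.** *Let $\frac12t^{-5/12}\le R\le t^{-5/12}$ and let $Q$ have sides in $[R,2R]$. For $t$ small enough,*

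$$\mathcal H_Q-t\,d\Gamma(\mu)-\frac{\mathcal N_+}{8R^2}\ge|Q|\big(e_0(\mu)t^2-Ct^{9/4}\big).\tag{A.1}$$

*Proof.* Suppose first that $n\le C_0t|Q|$, with $C_0$ arbitrary but fixed. We apply Lemma 5.1, and then Lemma 4.1 with $\ell=R$, $\kappa=1/R$, $m^2=\kappa^2/2$ and $M=0$. In this case $P_L$ is empty and $\mathcal R\le Ct^2R^2\log R$. Moreover, $m^2/2-t\|\mu\|\ge1/(8R^2)$. Since $t^2R^2\log R+t\le Ct^{9/4}|Q|$, we obtain (A.1).

Now let $n_0=\lceil(|e_0(\mu+1)|+1)\,t|Q|\rceil$. The bound just proved, applied with $\mu+1$, shows that the left side of (A.1) is non-negative for $n_0\le n\le2n_0$. For $n>2n_0$, we divide the particles into groups with sizes in $[n_0,2n_0]$ and drop the interaction between different groups. A symmetric wave function is symmetric in each group, so the left side of (A.1) is again non-negative. Since $e_0\le0$, (A.1) holds for all $n$. ∎

*Proof of Prop. 5.2.* Let $J=\lceil\ell t^{5/12}\rceil$ and $R=\ell/J$. Divide $[0,\ell]$ into consecutive intervals $I_1,\dots,I_J$ of length $R$, and consider the two partitions

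$$\{I_1\cup I_2,\;I_3\cup I_4,\dots\},\qquad\{I_1,\;I_2\cup I_3,\dots\}.$$

Let $\pi_1,\pi_2$ project onto the functions that are piecewise constant on these partitions, and let $\pi$ project onto the constants. If $\bar u_j$ is the mean of $u$ on $I_j$, then

$$\langle u,(2-\pi_1-\pi_2)u\rangle\ge\sum_j\|u-\bar u_j\|_{L^2(I_j)}^2+\frac R2\sum_j|\bar u_{j+1}-\bar u_j|^2\ge cJ^{-2}\langle u,(1-\pi)u\rangle,$$

by the discrete Poincaré inequality.

For three commuting projections,

$$\tfrac13\sum_i(1-\pi^{(i)})\le1-\pi^{(1)}\pi^{(2)}\pi^{(3)}\le\sum_i(1-\pi^{(i)}).$$

The inequality $2-\pi_1-\pi_2\ge cJ^{-2}(1-\pi)$ therefore also holds for the two product partitions of $Q$, whose boxes have sides $R$ or $2R$. We apply Neumann bracketing and Lemma A.1 to each of them and average the two bounds. This gives

$$\mathcal H_Q-t\,d\Gamma(\mu)\ge|Q|\big(e_0t^2-Ct^{9/4}\big)+\frac{d\Gamma(2-\pi_1-\pi_2)}{16R^2}\ge|Q|\big(e_0t^2-Ct^{9/4}\big)+c\ell^{-2}\mathcal N_+.\qquad∎$$
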